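\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\br}[1]{\langle #1\rangle}
\title{Exponential decay of correlations for generic tame automorphisms of $\Cc^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A generic tame automorphism of $\Cc^3$ has two equal dynamical degrees, so it is not cohomologically hyperbolic. We show that it nevertheless has a hyperbolic measure of maximal entropy, unique among measures with a logarithmic moment, which is exponentially mixing of all orders. The hypotheses are explicit, and the middle Lyapunov exponent has the sign of the drift of a random walk at infinity.
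\end{abstract}

\section{Introduction}
Let $f=h_{l-1}\circ\dots\circ h_0$ be a polynomial automorphism of $\Cc^3$, where
$$h_i(x,y,z)=(y,\,z,\,\delta_ix+P_i(y,z)),\qquad \delta_i\neq0,\quad \deg P_i=d_i\geq2 .$$
We assume that the homogeneous part of top degree of $P_i$ is
$$P_i^{\rm top}(y,z)=a_i\prod_{j=1}^{d_i}(z-\rho_{ij}y),$$
where $a_i\ne0$ and the \emph{roots} $\rho_{i1},\dots,\rho_{id_i}$ are distinct and nonzero. We call $f$ a \emph{H\'enon map of $\Cc^3$} and put $d:=d_0\cdots d_{l-1}$. These maps are the analogues of the Friedland--Milnor normal forms \cite{FM}: a generic word in the affine and elementary generators of the tame group is conjugate to one of them (Section~\ref{sec:entropy}). Those of degree $2$ appear in the classification of Forn{\ae}ss and Wu \cite{FW} and, in real dynamics, in the work of Lomel\'{\i} and Meiss \cite{LM}.

The ergodic theory of birational maps has been developed under the assumption that one dynamical degree is larger than all the others. Mixing measures of maximal entropy were constructed in that setting in \cite{BLS,Sib,BD,DV1}; see also \cite{GS}. Exponential decay of correlations is due to Dinh for H\'enon maps of $\Cc^2$ \cite{Dinh} and to Vigny for the generic birational maps of \cite{BD,DV1}, see \cite{Vigny}. Mixing of all orders and the central limit theorem followed \cite{BiD,DV2}. Recently Luo and Zhou \cite{LZ} proved, for these maps, uniqueness of the measure among \emph{adapted} measures. For an automorphism of $\Cc^3$, an invariant probability measure is called adapted if it integrates $\log^+|p|$.

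None of this applies to $f$. Indeed $\deg f^n=\deg f^{-n}=d^n$, so the first and second dynamical degrees are both equal to $d$. Cohomology gives no rate of decay and does not even predict the number of positive exponents. For equal degrees, the closest works we know are those of D\'eserti and Leguil \cite{DL} on a family of automorphisms of $\Cc^3$ fibered over H\'enon maps, of Protin \cite{Protin}, who constructs an invariant measure for the maps $(y,z,yz+\text{affine terms})$, and of Dinh, Kaufmann and Wu \cite{DKW} on correspondences of Riemann surfaces.

We show that the missing inequality between degrees is replaced by the sign of
$$\kappa(f):=\sum_{i=0}^{l-1}\frac1{d_i}\sum_{j=1}^{d_i}\log|\rho_{ij}|=\sum_{i=0}^{l-1}\frac1{d_i}\log\left|\frac{P_i^{\rm top}(1,0)}{P_i^{\rm top}(0,1)}\right| .$$
Let $C^\alpha$, $0<\alpha\leq1$, be the space of bounded real functions on $\Cc^3$ that are $\alpha$-H\"older for the Euclidean distance. It contains $C^\alpha(\P^3)$.

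\begin{theorem}\label{main}
Let $f$ be a H\'enon map of $\Cc^3$ with $\kappa(f)\neq0$ and with no periodic algebraic surface in $\Cc^3$. Then $f$ has a unique adapted measure $\mu$ of maximal entropy $\log d$. Moreover:
\begin{enumerate}
\item $\int|p|^\varepsilon d\mu<\infty$ for some $\varepsilon>0$.
\item The Lyapunov exponents satisfy $\chi_1>0>\chi_3$, and $\chi_2$ is nonzero and has the sign of $\kappa(f)$.
\item For all $q$ and $\alpha$ there are $C$ and $\theta<1$ such that, for $\varphi_i\in C^\alpha$ and $n_1\leq\dots\leq n_q$,
$$\Big|\mu\Big(\prod_{i=1}^q\varphi_i\circ f^{n_i}\Big)-\prod_{i=1}^q\mu(\varphi_i)\Big|\leq C\,\theta^{\min_i(n_{i+1}-n_i)}\prod_{i=1}^q\|\varphi_i\|_{C^\alpha}.$$
\item Every $\varphi\in C^\alpha$ satisfies the central limit theorem, possibly with variance $0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{generic}
These conclusions hold if $\kappa(f)\neq0$ and some $P_i$ has two roots whose ratio is not a root of unity. Hence, for any degrees $d_i\geq2$, they hold on an open dense set of full measure of the space of words $L_{l-1}\circ e_{l-1}\circ\dots\circ L_0\circ e_0$, where $L_i$ is an affine automorphism and $e_i(x,y,z)=(x+Q_i(y,z),y,z)$ with $\deg Q_i=d_i$.
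\end{corollary}

Here are some comments on the hypotheses.
\begin{itemize}
\item For $f=(y,z,\delta x+ay^2+byz+cz^2+\text{affine terms in }y,z)$ with $ac\neq0$, the condition $\kappa\neq0$ reads $|a|\neq|c|$. The Jacobian and the lower order terms are arbitrary.
\item Some hypothesis is necessary. The map $(y,z,x+z^2-y^2+z-y+1)$ has $\kappa=0$ and adds $1$ to the polynomial $x+z-y^2$. It has no invariant probability measure on $\Cc^3$.
\end{itemize}
Our rate $\theta$ comes from a compactness argument and is not explicit. We do not treat the case $\kappa=0$, measures that are not adapted, or dimensions larger than $3$.

Let us describe the proof when $\kappa<0$. In \cite{Dinh,Vigny}, correlations are controlled by currents of the form $d^{-n}(f^n)^*(\omega\wedge T^+)$, which are exponentially small because of the gap between the degrees. Here their mass does not decay. We prove that it escapes to infinity exponentially fast (Theorem~\ref{gap}). This plays the role of the gap between local degrees which is assumed in \cite{DNS} for horizontal-like maps.

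Near infinity, an orbit that does not escape superexponentially is multiplied at each step by one of the roots. Its logarithmic size is thus a random walk of drift $\kappa$. In Section~\ref{sec:infinity} we deduce that it is enough to rule out a positive closed $(2,2)$-current $R$ with $f^*R=d\cdot R$. This is the main difficulty, and it is dealt with in Section~\ref{sec:gap}. We consider a symmetric system of polynomial equations of degree $O(N^{1/3})$ on $N$-tuples of orbits. Permutations give it $N!\,c^N$ solutions, weighted by $R$. The drift gives a B\'ezout bound $(CN^{2/3})^N$, which is smaller. Sections~\ref{sec:measure}, \ref{sec:decay} and \ref{sec:entropy} then give the measure, the decay of correlations, and the entropy and exponents.

\section{Settings}\label{sec:settings}
The constants $C,c>0$ and $\theta<1$ may change from line to line. We extend $h_i$ periodically to $i\in\Zz$. An \emph{orbit} is a sequence $p_{i+1}=h_i(p_i)$. We write $p_i=(x_{i-1},x_i,x_{i+1})$, so that
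\begin{equation}\label{rec}
x_{i+2}=\delta_ix_{i-1}+P_i(x_i,x_{i+1}).
\end{equation}
Put $D_{i,j}:=d_i\cdots d_{j-1}$. The involution $(x,y,z)\mapsto(z,y,x)$ conjugates $f^{-1}$ to a H\'enon map with roots $1/\rho_{ij}$, hence with drift $-\kappa$. We call this \emph{the symmetry}. The third component of $f^n$ has degree $d^n$ and contains the monomial $z^{d^n}$. For $n\ge1$ the other two have smaller degree.

Let $A$ be any large enough number; constants may depend on it. Put $\br{y}:=\max(|y|,A)$ and
$$H:=\{|x|\leq A\max(\br y,\br z)\},\qquad V:=\{|z|\leq A\max(\br x,\br y)\}.$$
The symmetry exchanges $H$ and $V$. We call an orbit $p_0,\dots,p_N$ with $N\geq1$ \emph{balanced} if $p_0\in H$ and $p_N\in V$.

\begin{lemma}\label{cones}
Let $p=(x,y,z)\in H$ and $h_i(p)=(y,z,w)$.
\begin{enumerate}
\item If $|y|>A\br z$ or $|z|>A\br y$, then $|w|$ is comparable to $\max(|y|,|z|)^{d_i}$. In the second case $h_i(p)\notin V$.
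\item $h_i(H)\subset H$ and $h_i^{-1}(V)\subset V$.
\item On a balanced orbit, $A^{-1}\leq\br{x_{i+1}}/\br{x_i}\leq A$ for $0\leq i<N$, and $|p_i|\leq C\br{x_i}$ for $0\leq i\leq N$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), let $r=\max(|y|,|z|)>A^2$. The smaller of $|y|,|z|$ is at most $r/A$. So $|P_i(y,z)|$ is comparable to $r^{d_i}$, uniformly in $A$, while $|x|\leq r^2/A$. In particular $|w|>Ar$. This gives (1) and the invariance of $H$. The rest follows from this and the symmetry.
\end{proof}

From (2) and the definition of $V$ we get
\begin{equation}\label{growth}
\log^+|p_j|\leq\log^+|p_0|+C(j+1)\qquad\text{if }j\geq0\text{ and }p_j\in V.
\end{equation}
The symmetric statement holds for backward orbits ending in $H$.

We normalize $dd^c$ so that $dd^c\log|\zeta|$ is the Dirac mass on $\Cc$. Put
$$g_0:=\tfrac12\log(1+|p|^2),\qquad\omega:=dd^cg_0,\qquad\beta:=(1+|p|^2)^{-1}dd^c|p|^2 .$$
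Fix a smooth radial subharmonic function $\lambda\geq0$ on $\Cc$, equal to $\log|\zeta|$ for $|\zeta|\geq A$ and strictly subharmonic for $|\zeta|\leq A/2$. Then $dd^c\lambda$ is a probability measure.

Let $\Ccal$ be the cone of positive closed $(2,2)$-currents $R$ on $\Cc^3$ with $\deg R:=\int R\wedge\omega<\infty$, and $\Ccal_V$ the cone of those supported in $V$. Let $\|R\|_r$ be the Euclidean mass of $R$ in the ball of radius $r\geq1$. We have $\|R\|_r\leq Cr^2\deg R$, and conversely $\|R\|_r=O(r^2)$ implies $\deg R<\infty$. For $K\geq1$, let $\Ucal_K$ be the set of continuous psh functions with $0\leq u\leq\log^+|p|+K$. If $u\in\Ucal_K$, then $D_{i,j}^{-1}\,u\circ h_{j-1}\circ\dots\circ h_i\in\Ucal_{K+C}$, and likewise for the inverse maps.

We use the following classical facts (\cite[Chapter III]{Dem} and \cite[Appendix A.3]{DS2}).
\begin{itemize}
\item If $R\in\Ccal$ and $u\in\Ucal_K$, then $\int R\wedge dd^cu\leq\deg R$. So $h_i^{\pm1}$ multiplies degrees by at most $d_i$, and $\Lambda:=d^{-1}f^*$ acts on $\Ccal_V$ without increasing the degree.
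\item (Chern--Levine--Nirenberg, CLN for short.) Let $u,v$ be psh on a bounded domain, with $u$ bounded. On a compact subset, the mass of $R\wedge dd^cu$ is at most $C\|u\|_\infty\int R\wedge\omega$, and that of $|v|R\wedge dd^cu$ is at most $C\|u\|_\infty\int|v|R\wedge\omega$.
\item If $T$ is positive closed of bidimension $(k,k)$ and $u$ is continuous, psh and exhaustive on its support, then
\begin{equation}\label{LJ}
\int_{u<s}T\wedge(dd^ce^u)^k=e^{ks}\int_{u<s}T\wedge(dd^cu)^k .
\end{equation}
\end{itemize}

\begin{lemma}\label{product}
Let $(T_i,k_i,u_i)$ be finitely many data as in \eqref{LJ}, with $T_i$ strongly positive. On the product space put $T=\bigotimes T_i$, $k=\sum k_i$ and $W=\log\sum e^{u_i}$. Then
$$\int_{W<s}T\wedge(dd^cW)^k\leq\prod_i\nu_i,\qquad\text{where }\nu_i:=\int_{u_i<s}T_i\wedge(dd^cu_i)^{k_i}.$$
\end{lemma}
\begin{proof}
Put $t_i=e^{u_i-s}$. By \eqref{LJ}, the left side is $k!/\prod k_i!$ times the mass of $\{\sum t_i<1\}$ for the product of the measures $T_i\wedge(dd^ct_i)^{k_i}$. By \eqref{LJ} again, the $i$-th measure gives mass at most $\nu_it^{k_i}$ to $\{t_i<t\}$ for $t\leq1$. The indicator function of the simplex decreases in each variable, and the integral of $\prod k_it_i^{k_i-1}$ over the simplex is $\prod k_i!/k!$.
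\end{proof}

\section{Dynamics near infinity}\label{sec:infinity}
Fix $A'>0$. For $|y|$ large and $|w|\leq A'|y|$, the solutions of $P_i(y,z)=w$ are $z=\rho y+e_\rho(y,w)$, where $\rho$ is a root of $P_i$ and $e_\rho$ is holomorphic and bounded. Hence a balanced orbit $p_0,\dots,p_L$ that stays far from the origin has an \emph{itinerary} $(\rho_0,\dots,\rho_{L-1})$, defined by $x_{i+1}=\rho_ix_i+O(1)$. The next lemma says that itineraries are roughly equidistributed. It holds for either sign of $\kappa$ and any starting time.

\begin{lemma}\label{gibbs}
There is $c_1>0$ with the following property. Let $t$ be large and $1\leq L\leq2c_1t$. Let $E$ be the set of $p_0$ with $\big|\log|x_0|-t\big|\leq1$ such that $p_0,\dots,p_L$ is balanced and has a given itinerary. Then for $R\in\Ccal$ and $u\in\Ucal_K$,
$$\int_ER\wedge dd^c\big(u(p_L)\big)\leq CKt^3\deg R .$$
\end{lemma}
\begin{proof}
\emph{Step 1.} We parametrize $E$ by the polynomial functions
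$$\xi:=e^{-t}(x_{-1},x_0),\qquad b:=x_{L+1}/(\rho_0\cdots\rho_{L-1}e^t).$$
If $c_1$ is small, $|x_0|$ is comparable to $e^t$ and the errors $e_i:=x_{i+1}-\rho_ix_i$ are bounded, then
\begin{equation}\label{shadow}
x_i=\rho_0\cdots\rho_{i-1}x_0\,(1+O(e^{-t/2})),\qquad e^{t/2}\leq|x_i|\leq e^{3t/2}\qquad(0\leq i\leq L).
\end{equation}
So on $E$ the pair $(\xi,b)$ stays in a fixed compact subset of a product $\Omega\times\Delta$, where $\Omega\Subset\Cc\times\Cc^*$ and $\Delta$ is a disc.

Conversely, fix $(\xi,b)$ near $\overline{\Omega\times\Delta}$ and take $(e_i)_{0\le i<L}$ as unknown. Equation \eqref{rec} reads
$$e_i=e_{\rho_i}(x_i,\,x_{i+2}-\delta_ix_{i-1}).$$
By \eqref{shadow}, the second argument has modulus at most $A'|x_i|/2$, where $A'$ depends only on $f$ and $\Omega\times\Delta$. The right side therefore preserves a polydisc of fixed radius. By the Cauchy estimates its derivative is $O(e^{CL-t/2})$, so it is a contraction. Its fixed point gives a holomorphic function $x_1=\phi(\xi,b)$. Thus $(\xi,b)$ maps an open set $U\supset E$ biholomorphically onto $\Omega\times\Delta$.

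\emph{Step 2.} The maps $h_i$ are $e^{Ct}$-Lipschitz on the ball of radius $e^{2t}$. Hence $|b-b'|\leq e^{Ct^2}|\phi(\xi,b)-\phi(\xi,b')|$. It follows that the psh function
$$v:=\int_\Delta\log|x_1-\phi(\xi,b')|\,d\mathrm{Leb}(b')$$
satisfies $|v|\leq Ct^2$ for $\xi\in\Omega$ and $|x_1|\leq Ce^t$. On $U$, the current $dd^cv$ is a fixed multiple of $dd^c|b|^2$. We apply CLN after the dilation $p\mapsto e^{-t}p$. It shows that $R\wedge dd^c(|\xi|^2+|b|^2)$ has mass at most $Ct^2\deg R$ on the part of $U$ above a compact subset of $\Omega$.

Let $\chi(\xi,b)$ be a fixed cut-off function with compact support in $U$, equal to $1$ on $E$. Then
$$\int\chi\,R\wedge dd^c(u(p_L))=\int u(p_L)\,R\wedge dd^c\chi\leq C(K+t)t^2\deg R.\qedhere$$
\end{proof}

From now on, and until the proof of Theorem~\ref{main}, \textbf{we assume that $\kappa<0$}.

\begin{proposition}\label{tail}
Let $R\in\Ccal$, $u\in\Ucal_K$ and $F=h_{N-1}\circ\dots\circ h_0$. Let $m$ be one of the measures $D_{0,N}^{-1}R\wedge dd^c(u\circ F)$ and $D_{0,N}^{-1}F^*R\wedge dd^cu$. Then for $0\leq j\leq N$ and $s\geq0$,
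$$m\big\{p_0:\ p_0,\dots,p_N\text{ is balanced},\ |p_0|\leq e^{c(s+j)},\ |p_j|\geq e^s\big\}\leq CKe^{-cs}\deg R .$$
\end{proposition}
\begin{proof}
The mass of $m$ is at most $\deg R$, so we may take $s$ large. We may also assume $c_1\log A\leq1/4$. Put $t_i=\log\br{x_i}$ and $\kappa_0=|\kappa|/2l$. For an orbit in the above set, choose $i\leq j$ maximizing $t_i-\kappa_0(j-i)$. Put $t=\lfloor t_i\rfloor$ and $L=\lfloor c_1t\rfloor$. Then
\begin{equation}\label{level}
t\geq s-C+\kappa_0(j-i).
\end{equation}
We have $i\geq L$. Otherwise $s+j\leq Ct$ and $t\leq t_0+L\log A\leq(Cc+1/4)t+C$, which is false for $c$ small.

By maximality, $t_i-t_{i-L}\geq-\kappa_0L$. So the itinerary between the times $i-L$ and $i$ satisfies $\sum\log|\rho|\geq-\kappa_0L-1$. For the uniform probability on the $D_{i-L,i}$ itineraries, this sum has bounded independent terms and mean $-2\kappa_0L+O(1)$. By Hoeffding's inequality, the proportion of such itineraries is at most $Ce^{-ct}$.

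For fixed $i$, $t$ and itinerary, the mass is at most $CKt^4\deg R/D_{i-L,i}$. Indeed, for the first measure, push $R$ to the time $i-L$, pull $u$ back to the time $i$, and apply Lemma~\ref{gibbs} to each of the $O(t)$ values of $\lfloor t_{i-L}\rfloor$. For the second measure, do the same with the inverse maps. We conclude by summing over $i$ and $t$ subject to \eqref{level}.
\end{proof}

We now use the drift in the other direction. It is essential that the constants below do not depend on $\varepsilon$.

\begin{proposition}\label{drift}
For small $\varepsilon>0$ there are positively homogeneous functionals $M_\varepsilon$ on $\Ccal_V$ such that $M_\varepsilon(R)\leq\deg R$ and
\begin{align}
\|R\|_r&\leq Cr^{2+\varepsilon}M_\varepsilon(R),\label{mass}\\
M_\varepsilon(\Lambda R)&\leq(1-c\varepsilon)M_\varepsilon(R)+C\varepsilon\|R\|_{r_0},\label{LY}
\end{align}
with $C,c,r_0$ independent of $\varepsilon$, $r$ and $R$.
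\end{proposition}
\begin{proof}
By the symmetry, we may instead push forward currents supported in $H$ by a H\'enon map of positive drift. For a large constant $B$ and $\varepsilon\leq1/4$, put
$$g:=\log\max(\br y,|z|/B),\qquad M=M_\varepsilon(R):=\int e^{-\varepsilon g}R\wedge dd^cg .$$
On $H$ the function $g-\log^+|p|$ is bounded. Outside a compact subset of $H$, the current $dd^cg$ is supported in $\{|z|=B\br y\}$.

\emph{Step 1.} The function $(s-g)^+=\max(g,s)-g$ has compact support in $H$. The measure $R\wedge dd^c(s-g)^+$ has total mass $0$ and is at least $-1_{g\leq s}R\wedge dd^cg$. Integrating by parts gives
$$\int(s-g)^+R\wedge dd^c|p|^2\leq Ce^{2s}\int_{g\leq s}R\wedge dd^cg,$$
hence \eqref{mass}. Now let $v$ be locally a difference of continuous psh functions, with $v\leq g+\gamma$ on $H$ for a constant $\gamma$. In the same way,
$$\int(s-g)^+R\wedge dd^c(v-g)\leq\int_{g\leq s}(g+\gamma-v)R\wedge dd^cg .$$
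We integrate in $s$ against $\varepsilon^2e^{-\varepsilon s}ds$. When $R\wedge dd^cv$ has finite total variation, we obtain
\begin{equation}\label{stokes}
\int e^{-\varepsilon g}R\wedge dd^cv\leq M+\varepsilon\int(g+\gamma-v)e^{-\varepsilon g}R\wedge dd^cg .
\end{equation}
Our error terms will be bounded by $\mathcal E:=\int(1+|p|)^{-1/2}R\wedge\beta$. By \eqref{mass}, for every $\eta>0$ there are $C$ and $r$, independent of $\varepsilon$, with $\mathcal E\leq\eta M+C\|R\|_r$.

\emph{Step 2.} Consider one factor $h_i(p)=(y,z,w)$, with roots $\rho_j$. Put
$$G:=\frac1{d_i}\log\frac{\max(B\br z,|w|)}{|a_i|}-\log B,\qquad\nu:=R\wedge dd^cG .$$
Since $G-d_i^{-1}g\circ h_i$ is constant, $M':=M_\varepsilon(d_i^{-1}(h_i)_*R)=\int e^{-\varepsilon g\circ h_i}d\nu$.

On $H$ we have $|w|\leq|a_i|(Be^g)^{d_i}(1+O(1/B))$, with equality when $|z|=B\br y$. So $G\leq g+O(1/B)$ on $H$, and $G=g+O(1/B)$ on $H\cap\mathrm{supp}\,dd^cg$ outside a compact set. By \eqref{stokes} and CLN,
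\begin{equation}\label{total}
\int e^{-\varepsilon g}d\nu\leq(1+O(\varepsilon/B))M+C_B\,\varepsilon\,\mathcal E .
\end{equation}

\emph{Step 3.} On the support of $\nu$ we have $|w|\leq B\br z$. By Lemma~\ref{cones}, outside a compact set this support splits into pieces $Z_j$ on which $z=\rho_jy+O(1)$. On $Z_j$ we have $g\circ h_i-g=\log|\rho_j|+O(e^{-g})$. Let $\chi_j$ be a cut-off function of $z/y$, with small support and equal to $1$ near $\rho_j$. Outside a large ball put
$$G_j:=\log|z-\rho_jy|+\chi_j\log\frac{\max(B|z|,|w|)}{|P_i^{\rm top}(y,z)|},$$
and extend it to a neighborhood of $H$ using a cut-off function. The two poles cancel, so $G_j$ is continuous. On $H$ we have $G_j\leq g+C_B$, and $|G_j-g|\leq C_B$ on $\mathrm{supp}\,dd^cg$.

Where $d\chi_j\neq0$, the second logarithm is pluriharmonic and $O(1/|p|)$ on a conical neighborhood. Hence, on $H$ and outside a compact set,
$$dd^cG_j=d_i\chi_j\,dd^cG+O(|p|^{-1})\beta .$$
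Now \eqref{stokes} and CLN give
\begin{equation}\label{piece}
\int_{Z_j}e^{-\varepsilon g}d\nu\leq d_i^{-1}(1+C_B\varepsilon)M+C_B\,\mathcal E .
\end{equation}

\emph{Step 4.} Let $b_j=\log|\rho_j|$ and $b=\max b_j$. On $Z_j$,
$$e^{-\varepsilon(g\circ h_i-g)}\leq(1-\varepsilon b+C_B\varepsilon^2)+\varepsilon(b-b_j)+C_B\varepsilon e^{-g}.$$
On the remaining compact set the same bound holds without the second term. We integrate against $e^{-\varepsilon g}\nu$. We use \eqref{total} for the first term, \eqref{piece} for the second, and CLN on dyadic balls for the third. This gives
$$M'\leq\Big(1-\frac{\varepsilon}{d_i}\sum_jb_j+O(\varepsilon/B)+C_B\varepsilon^2\Big)M+C_B\,\varepsilon\,\mathcal E .$$
Choose $B$ large, then $\eta$ and $\varepsilon$ small, and compose the $l$ inequalities. The drift is positive, so we get \eqref{LY}.
\end{proof}

\section{Escape of mass}\label{sec:gap}
From now on, and until the proof of Theorem~\ref{main}, \textbf{we also assume that $f$ has no periodic algebraic surface}.

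\begin{theorem}\label{gap}
There are $C$ and $\theta<1$ such that $\|\Lambda^nR\|_r\leq Cr^3\theta^n\deg R$ for all $R\in\Ccal_V$, $r\geq1$ and $n\geq0$.
\end{theorem}

This is a consequence of the following proposition.

\begin{proposition}\label{rigid}
If $R\in\Ccal_V$ and $\Lambda R=R$, then $R=0$.
\end{proposition}
\begin{proof}
Assume that $R\neq0$.

\emph{Step 1. $R$ gives no mass to algebraic surfaces.} The Lelong numbers of $R$ are bounded, and the one at $f(p)$ is $d$ times the one at $p$. So they vanish, and $R$ gives no mass to curves. Let $Y$ be an irreducible surface. The currents $1_YR$ and $R-1_YR$ are closed by the Skoda--El Mir theorem. The operator $\Lambda$ increases neither of their degrees and preserves the sum, so it preserves both. Hence all the currents $1_{f^{-n}(Y)}R=\Lambda^n(1_YR)$ have the same degree. As $Y$ is not periodic, this degree is $0$.

\emph{Step 2. Good orbits.} For one of the linear forms $\ell=x$ and $\ell=x+y$ we have $R\wedge dd^c|\ell|^2\neq0$. Otherwise $R$ would be invariant under translations in $z$, which is impossible in $V$. After increasing $A$, the measure $m:=R\wedge dd^c\lambda(\ell)$ gives positive mass to a ball contained in $H$.

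The support of $R$ is invariant, so the orbits of $m$-almost all points of this ball are balanced. Since $R=\Lambda^nR$, Proposition~\ref{tail} applies to $m$. By Markov's inequality there are $c_2>0$ and subsets $E_n$ of the ball, with $m(E_n)\geq c_2$, on which
$$|f^n(q)|\leq C,\qquad\sum_{j\leq n}\log(2+|f^j(q)|)\leq Cn .$$
By the chain rule there is $K_0$ such that, for $q\in E_n$, we have $\|Df^n(q)\|\leq e^{K_0n}$, and the first two derivatives of $f^{-n}$ are at most $e^{K_0n}$ on the ball of center $f^n(q)$ and radius $e^{-K_0n}$.

From now on $n$ tends to infinity along a sequence for which $f^n_*(m|_{E_n})$ has a limit $m_\infty$. We claim that $m_\infty$ gives no mass to any algebraic surface $\{Q=0\}$. By Step 1 there is a convex increasing function $\chi$, with $\chi(-\infty)=-\infty$, such that $\chi(\log|Q|)$ is integrable for $R\wedge\omega$ on a large ball. Moreover $f^n_*m=R\wedge dd^cu_n$ with $u_n\in\Ucal_C$. By CLN, $\chi(\log|Q|)$ is integrable for $m_\infty$. This proves the claim.

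\emph{Step 3. A weak decay for planes.} For $|a|\leq A$, the plane $\Sigma_a=\{\ell=a\}$ is contained in $H$. Let $y_n,z_n$ be the last two components of $f^n$ and put $\gamma_n=\log\max(1,|y_n|,|z_n|)$. We claim that there is $c_0>0$ such that
\begin{equation}\label{weak}
\int_{\Sigma_a\cap\{|y|<e^{c_0n}\}}(dd^c\gamma_n)^2\leq Cd^n/n .
\end{equation}
Indeed, $(dd^c\gamma_n)^2=dd^c\log^+|y_n|\wedge dd^c\log^+|z_n|$. On $\Sigma_a$, the function $z_n$ is a polynomial of degree $d^n$ in $z$ with constant leading coefficient. So the function
$$\psi(\tau):=d^{-n}\int_{\Sigma_a\cap\{y=\tau\}}\log^+|y_n|\,dd^c\log^+|z_n|\ \geq0$$
is subharmonic, and $dd^c\psi$ is the image of $d^{-n}(dd^c\gamma_n)^2$ under $y$. Proposition~\ref{tail}, applied to lines, gives $\psi\leq C$ for $|\tau|\leq e^{2c_0n}$. Jensen's formula gives \eqref{weak}.

\emph{Step 4. A system with many solutions.} Let $k$ be an integer and $N=k^3$. There is a polynomial map $\phi:\Cc^3\to\Cc^{3N}$ of degree at most $D:=6k$ such that the Jacobian determinant $J$ of $(q_1,\dots,q_N)\mapsto\sum\phi(q_i)$ is not identically zero. Indeed, for each point $o$ of the grid $\{1,\dots,k\}^3$, take the three coordinates of $(q-o)L_o(q)^2$, where $L_o$ is the Lagrange polynomial of $o$. The Jacobian matrix at the grid is then the identity.

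Fix $k$. By Step 2 and Fubini's theorem, $J\neq0$ almost everywhere for $m_\infty^{\otimes N}$. So there is $\eta>0$ such that, for large $n$, the set
$$\mathcal G_n:=\{q\in E_n^N:\ |J(f^n(q_1),\dots,f^n(q_N))|>\eta\}$$
satisfies $m^{\otimes N}(\mathcal G_n)\geq c_2^N/2$. For $p,q\in(\Cc^3)^N$ put
$$F(p,q):=\sum_i\phi(f^n(p_i))-\sum_i\phi(f^n(q_i)).$$
Here the $p_i$ are independent variables. Let $K=3K_0$. Let $v$ be a smooth radial psh function on $\Cc^{3N}$ with $v\geq-Kn-1$, equal to $\log|b|$ for $|b|\geq e^{-Kn}$. Then $(dd^cv)^{3N}$ is a probability measure carried by $\{|b|\leq e^{-Kn}\}$. Consider the positive measure
$$\Theta:=(dd^c(v\circ F))^{3N}\wedge\bigwedge_idd^c\lambda(\ell(p_i))\wedge\bigwedge_iR(q_i).$$

Let $q\in\mathcal G_n$ and $|b|\leq e^{-Kn}$. In the variables $f^n(p_i)$, $f^n(q_i)$, the inverse function theorem solves $F=b$ by a map that is $O(|b|)$-close to the identity in $C^1$ norm, uniformly in $n$. By Step 2, in the original variables this is a solution $p=p^b(q)$ whose value and derivative at $q$ are $O(e^{-K_0n})$-close to those of the identity.

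Let $\mathcal O$ be the set of these pairs $(p^b(q),q)$. Using $(b,q)$ as coordinates on it, we get $\Theta(\mathcal O)\geq m^{\otimes N}(\mathcal G_n)-o(1)$. The measure $\Theta$ is invariant under permutations of the $p_i$. The $N!$ images of $\mathcal O$ are disjoint, because $|J|>\eta$ keeps the points $f^n(q_i)$ uniformly apart. Their union $\mathcal O'$ therefore satisfies
\begin{equation}\label{lower}
\Theta(\mathcal O')\geq N!\,c_2^N/2-o(1).
\end{equation}

\emph{Step 5. A B\'ezout bound.} The measure $\Theta$ is an average of the measures $T\wedge(dd^c(v\circ F))^{3N}$, where $T$ is the tensor product of $N$ planes $[\Sigma_a]$ and $N$ copies of $R$. Put $t=(K+1)n$ and $K'=3(K+1)/c_0$. Define
\begin{gather*}
u:=2D\gamma_n+K'\log^+|y|-t,\qquad u':=2D\log^+|f^n|-t,\\
W:=\log\sum_i\big(e^{u(p_i)}+e^{u'(q_i)}\big).
\end{gather*}
Below, $O(1)$ may depend on $k$ but not on $n$. On $\mathcal O'$, the points $p_i$, $f^n(p_i)$ and $f^n(q_i)$ are bounded. So there $W\leq-t+O(1)<v\circ F$.

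Since $f^n(\Sigma_a)\subset H$, we have $\log^+|f^n|\leq\gamma_n+O(1)$ on $\Sigma_a$. Hence $u$ is exhaustive on $\Sigma_a$, and $v\circ F\leq(W+t)/2+O(1)$ on the support of $T$. It follows that $\max(W,v\circ F)=W$ near $\{W=2t\}$. By Stokes' formula,
$$\int_{\mathcal O'}T\wedge(dd^c(v\circ F))^{3N}\leq\int_{W<2t}T\wedge(dd^cW)^{3N}.$$
We bound the right side by Lemma~\ref{product}. The set $\{u<2t\}$ is contained in $\{|y|<e^{c_0n}\}$. So \eqref{weak} gives
$$\int_{\Sigma_a\cap\{u<2t\}}(dd^cu)^2\leq(4DK'+CD^2/n)\,d^n .$$
On the other hand $\int R\wedge dd^cu'\leq2D\deg(f^n_*R)=2Dd^{-n}\deg R$. We compare with \eqref{lower} and let $n\to\infty$:
$$N!\,c_2^N/2\leq(8K'D^2\deg R)^N .$$
The constants $c_2$ and $K'$ do not depend on $k$. Taking $N$-th roots gives $k^3\leq Ck^2$ for all $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By Proposition~\ref{drift}, it is enough to find $\varepsilon$ and $n$ such that $M_\varepsilon(\Lambda^nR)\leq(1-\varepsilon)M_\varepsilon(R)$ on $\Ccal_V$. Suppose there are none. Then for each large $n$, with $\varepsilon=n^{-2}$, there is $R$ with $M_\varepsilon(R)=1$ and $M_\varepsilon(\Lambda^nR)\geq1-\varepsilon$.

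By \eqref{mass} and \eqref{LY}, $\Lambda$ multiplies $M_\varepsilon$ by at most $1+C\varepsilon$. So $1/2\leq M_\varepsilon(\Lambda^jR)\leq2$ for $j\leq n$. Summing \eqref{LY} and dividing by $n\varepsilon$, we see that $R_n:=\frac1n\sum_{j<n}\Lambda^jR$ satisfies $\|R_n\|_{r_0}\geq c$. By \eqref{mass}, $\|R_n\|_r\leq Cr^{2+\varepsilon}$ and $\Lambda R_n-R_n\to0$. Any limit value of $R_n$ is thus nonzero, invariant and supported in $V$. It has quadratic mass growth since $\varepsilon\to0$. This contradicts Proposition~\ref{rigid}.
\end{proof}

\section{Construction of the measure}\label{sec:measure}
Let $(x',y',z')$ be linear coordinates close enough to $(x,y,z)$, depending on $A$. We need this freedom only for the proof of uniqueness. Put
\begin{gather*}
S_0:=dd^c\lambda(x')\wedge dd^c\lambda(y'),\qquad T_0:=dd^c\lambda(z'),\\
S_a:=d^{-a}f^a_*S_0,\qquad T_m:=d^{-m}(f^m)^*T_0,\qquad\mu_{a,m}:=S_a\wedge T_m .
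\end{gather*}
The form $S_a$ is supported in $H$ and has degree $1$. It is an average of currents $d^{-a}[\gamma]$, where $\gamma$ is the image of a line under $f^a$. On the polynomial curve $\gamma$, the coordinate $z$ has degree $d^a$, and $x,y$ have smaller degree if $a\geq1$. The form $T_m$ is supported in $V$, and $T_m=dd^cu_m$ with $u_m=d^{-m}\lambda(z'\circ f^m)\in\Ucal_C$.

So $\mu_{a,m}$ is a probability measure, and $f_*\mu_{a,m}=\mu_{a+1,m-1}$. Since $\mathrm{supp}\,S_0\cap V$ is compact, Proposition~\ref{tail} gives
\begin{equation}\label{tight}
\mu_{a,m}\{|p|\geq e^s\}\leq Ce^{-cs},\qquad\int_V\log^+|p|\,S_a\wedge\omega\leq C .
\end{equation}

An \emph{observable with times $n_1,\dots,n_q$} is a function $\Phi=F(f^{n_1},\dots,f^{n_q})$, where either $F$ has norm at most $1$ in $C^2((\P^3)^q)$, or $F=\sum g_0(p_i)$. In both cases
$$|F|\leq1+\sum g_0(p_i),\qquad\pm dd^cF\leq C\sum\omega(p_i),\qquad dF\wedge d^cF\leq C\sum\beta(p_i).$$
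Constants may now depend on $q$. The next two lemmas let us change the forms $S_0$ and $T_0$. The first uses the Cauchy--Schwarz argument of \cite[Section 3]{Vigny}, with Theorem~\ref{gap} in place of the gap between degrees.

\begin{lemma}\label{left}
Let $\Gamma$ be a smooth $3$-form such that $\mathrm{supp}\,\Gamma\cap V$ lies in the ball of radius $r\geq2$, on which $|\Gamma|\leq1$. If the times of $\Phi$ are in $[n,m]$, then $|\int\Phi\,d\Gamma\wedge T_m|\leq Cr^C\theta^n$.
\end{lemma}
\begin{proof}
By Stokes' formula and the Cauchy--Schwarz inequality, the square of the integral is at most $Cr^C\sum_i\|(f^{n_i})^*\beta\wedge T_m\|_r$. By \eqref{growth}, $f^{n_i}$ sends the relevant part of $\mathrm{supp}\,T_m$ into the ball of radius $Cre^{Cn_i}$. On that ball $\beta\leq C\Omega$, where $\Omega$ is a sum of $O(n_i+\log r)$ dilates of $\omega$. Now
$$(f^{n_i})^*\Omega\wedge T_m=\Lambda^{n_i}(\Omega\wedge T_{m-n_i}),$$
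and $\Omega\wedge T_{m-n_i}\in\Ccal_V$ has degree $O(n_i+\log r)$. We apply Theorem~\ref{gap}.
\end{proof}

\begin{lemma}\label{right}
Let $w$ be a smooth function with $|w|\leq1+1_V\log^+|p|$ on $H$. Assume that on each curve $\gamma$ of $S_a$ it is harmonic near infinity and tends to $0$. If the times of $\Phi$ are in $[-a,-n]$, then $|\int\Phi\,S_a\wedge dd^cw|\leq C\theta^n$.
\end{lemma}
\begin{proof}
In the parameter $t$ of $\gamma$ we have $w=O(1/|t|)$, $dw=O(1/|t|^2)$, $\Phi=O(\log|t|)$ and $d\Phi=O(1/|t|)$. So we can integrate by parts. The integral is then at most a constant times the sum, over $j=-n_i$, of
$$\int|w|\,S_a\wedge f^j_*\omega=d^{-j}\int|w\circ f^j|\,S_{a-j}\wedge\omega\leq C(j+1)d^{-j}.$$
The last inequality follows from \eqref{growth} and \eqref{tight}.
\end{proof}

\begin{proposition}\label{measure}
As $a,m\to\infty$, the measures $\mu_{a,m}$ converge to an invariant probability measure $\mu$ with $\mu\{|p|\geq e^s\}\leq Ce^{-cs}$. It does not depend on $A$, $\lambda$ or $(x',y',z')$. If the times of $\Phi$ are in $[-a+n,m-n]$, then
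$$|\mu_{a,m}(\Phi)-\mu(\Phi)|\leq C\theta^n .$$
\end{proposition}
\begin{proof}
Let $Y$ be the set where the real and imaginary parts of $x$ and $y$ are bounded by $(C+|z|^2)^{1/2}/4A$. Then $Y\cap V$ is compact. For $C$ large, the closed form $S_1-S_0$ is supported in the interior of $Y$, and it has integral $0$ on each plane $\{z=\mathrm{const}\}$. By the Poincar\'e lemma with compact supports in the fibers, it equals $d\Gamma$ with $\Gamma$ supported in $Y$. We move the origin of time to $-a$ and apply Lemma~\ref{left}. This gives $|\mu_{a+1,m}(\Phi)-\mu_{a,m}(\Phi)|\leq C\theta^n$.

By Lemma~\ref{cones}, $u_1-u_0$ is bounded on $H\setminus V$. On the curves of $S_j$, $j\geq1$, it is harmonic near infinity and tends to a fixed constant. We move the origin of time to $m$ and apply Lemma~\ref{right}. This gives $|\mu_{a,m+1}(\Phi)-\mu_{a,m}(\Phi)|\leq C\theta^n$.

The first bound improves geometrically as $a$ grows, and the second as $m$ grows. Summing them and using \eqref{tight}, we get the convergence, the rate and the invariance. For two choices of data, work with the larger $A$: the same two arguments apply to the differences of the forms $S_0$ and of the forms $T_0$.
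\end{proof}

\section{Decay of correlations}\label{sec:decay}
In this section $(x',y',z')=(x,y,z)$.

\begin{proposition}\label{split}
Fix $q$ and $C_0$. Let $\Psi$ and $\Phi$ be observables given by $C^2$ functions of at most $q$ points, with times in $[-C_0n,-n]$ and $[n,C_0n]$ respectively. Then
$$|\mu(\Psi\Phi)-\mu(\Psi)\mu(\Phi)|\leq C\theta^n .$$
\end{proposition}
\begin{proof}
We separate the past from the future by a large random translation at time $0$. Let $r=e^{\eta n}$ with $\eta$ small, and put $\sigma_r(\zeta)=dd^c\lambda(\zeta/r)$. Let $dv$ be the probability measure $\sigma_r^{\otimes3}$ on $\Cc^3$, and $\tau_v$ the translation by $v$. For $a,m\geq(C_0+1)n$, put
$$X:=\int\tau_v^*(\Phi T_m)\,dv,\qquad I(\Psi,\Phi):=\int\Psi\,S_a\wedge X .$$
In Steps 1 and 2 we prove that, for observables of both types,
\begin{equation}\label{decouple}
I(\Psi,\Phi)=\mu(\Psi)\mu(\Phi)+O(\theta^n).
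\end{equation}
By \eqref{growth}, $\Psi$ and $\Phi$ are $O(n+\log^+|p|)$ on the supports of $S_a$ and $T_m$ respectively.

\emph{Step 1.} Let $Z=\{\max(|x|,|y|)\leq r^{3/4}\}$. Consider a point $p\in\mathrm{supp}\,S_a\setminus Z$ with $|z|\leq C(r+|x|+|y|)$. Then $|z|$ is much smaller than $\max(|x|,|y|)^2$. By Lemma~\ref{cones}(1), the preceding point $h_{-1}^{-1}(p)$ lies in $V$. So Proposition~\ref{tail} applies to the orbit ending at that point. For $u\in\Ucal_{Cn}$, it shows that the integral of $(n+\log^+|p|)^2S_a\wedge dd^cu$ over such $p$ is $O(n^3r^{-c})$.

Taking $u=u_m\circ\tau_v$, we see that the complement of $Z$ contributes $O(n^3r^{-c})$ to $I$.

\emph{Step 2.} On $Z$, the form $X$ vanishes for $|z|\geq Cr$. The mass of $T_m$ in the ball of radius $Cr$ is $O(r^4)$. So on $Z$ the coefficients of $X$ are $O(nr^{-2})$ and their derivatives are $O(nr^{-3})$.

Let $X^0$ be the restriction of $X$ to the $z$-axis, viewed as a form in the variable $z$ on $\Cc^3$. On $Z$, the coefficient of $dz\wedge d\bar z$ in $X-X^0$ is $O(nr^{-9/4})$. On $Z\cap\{|z|\leq Cr\}$, the mass of $S_a\wedge dd^c|z|^2$ is $O(r^2)$, and that of $S_a\wedge dd^c(|x|^2+|y|^2)$ is $O(r^{3/2})$. By the Cauchy--Schwarz inequality,
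$$\int_Z\Psi\,S_a\wedge(X-X^0)=O(n^2r^{-1/4}).$$
Since $\pm X^0\leq Cn\,\sigma_{Cr}(z)$, Step 1 also applies to $X^0$. Thus $I=\int\Psi\,S_a\wedge X^0+O(n^3r^{-c})$.

The integral of $X^0$ over the $z$-axis is
$$b:=\int\Phi\,\sigma_r(x)\wedge\sigma_r(y)\wedge T_m .$$
The form $\sigma_r(x)\wedge\sigma_r(y)-S_0$ has a primitive of size $O(r^C)$ supported in $\{|x|,|y|\leq Cr\}$. By Lemma~\ref{left} and Proposition~\ref{measure}, $b=\mu(\Phi)+O(r^C\theta^n)$.

Finally, $X^0-bT_0=dd^cw(z)$, where $w=O(n^2)$ is harmonic near infinity and tends to $0$. By Lemma~\ref{right} and Proposition~\ref{measure}, $\int\Psi\,S_a\wedge X^0=b\,\mu(\Psi)+O(n^2\theta^n)$. For $\eta$ small, this proves \eqref{decouple}.

\emph{Step 3.} We remove the translation by plurisubharmonicity, using both signs as in \cite{Dinh}. Let $G_-$ and $G_+$ be the observables $\sum g_0\circ f^{n_i}$ with the times of $\Psi$ and $\Phi$ respectively. For a constant $C_1$ depending only on $q$, the two functions
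$$U(p,p'):=\pm\Psi(p)\Phi(p')+C_1G_-(p)+C_1G_+(p')$$
are psh. For a curve $\gamma$ of $S_a$, the polynomial $t\mapsto z\circ f^m(\gamma(t)+v)$ has degree $d^{a+m}$, and its leading coefficient does not depend on $v$. So the sum of $U(\gamma(t),\gamma(t)+v)$ over a fiber of this polynomial is psh in $v$. Hence so is
$$v\mapsto\int U(p,p+v)\,S_a\wedge\tau_v^*T_m .$$
The submean inequality at $v=0$ and \eqref{decouple} give
$$\mu_{a,m}(\pm\Psi\Phi+C_1G_-+C_1G_+)\leq\pm\mu(\Psi)\mu(\Phi)+C_1\mu(G_-+G_+)+C\theta^n .$$
We let $a,m\to\infty$. The terms $G_\pm$ cancel, and the proposition follows.
\end{proof}

\begin{corollary}\label{stat}
The measure $\mu$ satisfies (3) and (4) of Theorem~\ref{main}. Moreover, if $\varphi\in C^\alpha$ and $\mu(\varphi)=0$, the fourth moment of $\sum_{j<n}\varphi\circ f^j$ is $O(n^2)$.
\end{corollary}
\begin{proof}
Let $\|\varphi\|_{C^\alpha}\leq1$. Cut $\varphi$ off at the radius $e^{\eta n}$ and regularize it at the scale $e^{-\eta n}$. The result is bounded by $1$, has norm $O(e^{C\eta n})$ in $C^2(\P^3)$, and is $O(e^{-c\eta n})$-close to $\varphi$ in $L^1(\mu)$. So Proposition~\ref{split} extends, with another $\theta$, to products of functions $\varphi_i\circ f^{n_i}$ with $\|\varphi_i\|_{C^\alpha}\leq1$.

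Given $n_1\leq\dots\leq n_q$, place the origin of time in the middle of the largest gap. The moment of every subfamily then factorizes across this gap, with an error $O(\theta^{n_q-n_1})$ for some $\theta<1$ depending on $q$. Induction on $q$ gives (3).

It also follows that the joint cumulant of the functions $\varphi\circ f^{n_i}$ is $O(\theta^{n_q-n_1})$. So every cumulant of $\sum_{j<n}\varphi\circ f^j$ is $O(n)$, and the variance divided by $n$ converges. This gives the fourth moment and, by the method of moments as in \cite{BG}, the central limit theorem.
\end{proof}

\section{Entropy, exponents and uniqueness}\label{sec:entropy}
Every invariant probability measure on $\Cc^3$ has entropy at most $\log d$, the logarithm of the largest dynamical degree \cite{DS1,Guedj}. For the reverse inequality we use Yomdin's method, as in \cite{DV1}.

\begin{proposition}\label{entropy}
The measure $\mu$ has entropy $\log d$.
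\end{proposition}
\begin{proof}
Fix integers $s$ and $L$. Let $\mathcal P$ be a partition of $\Cc^3$ into cubes of side $\eta$ whose boundaries have $\mu$-measure $0$. Put
$$\Delta_\eta(p):=\max\Big(1,\ \max_{1\leq j\leq s}\eta^{j-1}\sup_{B(p,10\eta)}\|D^jf^L\|\Big).$$
Call \emph{chart} a map $[0,1]^2\to\Cc^3$ whose derivatives of orders $1,\dots,s$ are at most $\eta$. Yomdin's lemma \cite[Section 3]{Gromov} says the following. If a chart meets the cube of $p$, then the part of its image under $f^L$ lying in a given cube is covered by $C(s)\Delta_\eta(p)^{2/s}$ charts.

We apply this $n$ times to the lines of $S_0$. For an atom $Q$ of $\bigvee_{j\leq n}f^{-jL}\mathcal P$ and $p\in Q$, we get
$$\mu_{0,nL}(Q)\leq Cd^{-nL}\prod_{j<n}C(s)\Delta_\eta(f^{jL}(p))^{2/s}.$$
The averages $\frac1n\sum_{j<n}f^{jL}_*\mu_{0,nL}$ converge to $\mu$. By \eqref{tight}, the entropies of the finite refinements of $\mathcal P$ and the integral of $\log\Delta_\eta$ pass to the limit. So Misiurewicz's proof of the variational principle gives
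$$Lh_\mu(f)\geq L\log d-\log C(s)-\frac2s\int\log\Delta_\eta\,d\mu .$$
As $\eta\to0$, the integral tends to $\int\log^+\|Df^L\|\,d\mu\leq CL$. We let $L\to\infty$ and then $s\to\infty$.
\end{proof}

Let $\nu$ be an ergodic adapted measure. Pesin theory and Ruelle's inequality apply to it \cite{KS,DT}. For $\eta>0$, almost every $p$ carries a Hermitian norm with $c|v|\leq\|v\|_p\leq C(p)|v|$ and $C(f^{\pm1}(p))\leq e^\eta C(p)$. For these norms the Oseledets spaces are orthogonal, $Df$ stretches the space of exponent $\chi$ by a factor between $e^{\chi-\eta}$ and $e^{\chi+\eta}$, and $\|D^2f\|\leq C(p)$ on the ball of radius $1/C(p)$. We call these balls \emph{Pesin charts}. The next proof follows the volume argument of \cite{DT}.

\begin{proposition}\label{exponents}
If $\nu$ has entropy $\log d$, then $\chi_1>0>\chi_2\geq\chi_3$.
\end{proposition}
\begin{proof}
Ruelle's inequality for $f$ and $f^{-1}$ gives $\chi_1>0>\chi_3$. Fix a ball of $\nu$-measure larger than $9/10$, and let $\mathcal B$ be the concentric ball of twice the radius. On $\mathcal B$, the form $\omega^2$ is dominated by a smooth superposition of lines of directions $(1,0,0)$, $(1,1,0)$ and $(1,0,1)$. This superposition belongs to $\Ccal_V$ for $A$ large. By Theorem~\ref{gap},
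\begin{equation}\label{volume}
\int_{\mathcal B\cap f^{-n}(\mathcal B)}\omega\wedge(f^n)^*\omega^2\leq C\theta^nd^n .
\end{equation}

Assume that $\chi_2\geq0$. Let $\eta$ be small, and let $E$ be a subset of the smaller ball, of measure at least $3/4$, on which $C(p)$ is bounded. For some small $r>0$ and all large $n$, the set $E\cap f^{-n}(E)$ contains $d^ne^{-\eta n}$ points that are $(n,2r)$-separated \cite{Katok}.

Let $p$ be one of them. In the Pesin chart at $f^j(p)$, take the box of size $ce^{-\eta n-3\eta j}$. Cut the first box by the planes parallel to the sum of the Oseledets spaces of nonnegative exponent. By the graph transform, each of these planes contains a piece whose orbit stays in the boxes and whose $n$-th image is a graph across the last box. So the Bowen ball of center $p$ and radius $r$ contributes at least $ce^{-C_2\eta n}$ to \eqref{volume}, where $C_2$ is an absolute constant. These Bowen balls are disjoint. For $\eta$ small this contradicts \eqref{volume}.
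\end{proof}

For uniqueness we use the principle, familiar from countable Markov shifts, that a measure of maximal entropy cannot be transient.

\begin{proposition}\label{unique}
If $\nu$ has entropy $\log d$, then $\nu=\mu$.
\end{proposition}
\begin{proof}
Otherwise there is $\varphi\in C^2(\P^3)$ with $\mu(\varphi)=0$ and $\nu(\varphi)=3$. Let $E^u$ and $E^s$ be the unstable line and the stable plane of $\nu$. Take $A$ so large that $\nu$ charges the ball of radius $A/4$. By Fubini's theorem we can choose $(x',y',z')$ so that, $\nu$-almost everywhere, the line $\{x'=y'=0\}$ is transverse to $E^s$ and $dz'$ does not vanish on $E^u$.

Put $\varphi_n=\sum_{j<n}\varphi\circ f^j$. After discarding the first and last $\sqrt n$ terms, Proposition~\ref{measure} and the fourth moment in Corollary~\ref{stat} give
\begin{equation}\label{deviation}
\mu_{0,n}\{\varphi_n\geq n\}\leq C/n^2 .
\end{equation}
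Let $\eta$ be small compared with the exponents. Choose a subset $E$ of the ball of radius $A/4$, with $\nu(E)>0$, on which $C(p)$ is bounded, the two transversalities are uniform, and $\varphi_n\geq2n$ for $n\geq n_0$. For $p\in E\cap f^{-n}(E)$ put
$$U_n(p,r):=\{p':\ |f^j(p')-f^j(p)|\leq re^{-2\eta\min(j,n-j)}\ \text{ for }0\leq j\leq n\}.$$
Fix $r$ so small that the orbits of $U_n(p,4r)$ stay in the part of the Pesin charts where $f$ is close to its differential.

By the graph transform, each line of $S_0$ passing close enough to $p$ contains a disc in $U_n(p,r)$ whose $n$-th image has a fixed size and, for large $n$, is almost tangent to $E^u$. Since $dd^c\lambda>0$ on the disc of radius $A/2$, we get $\mu_{0,n}(U_n(p,r))\geq cd^{-n}$. Moreover $\varphi_n\geq n$ on $U_n(p,r)$ for large $n$. Take a maximal disjoint family of such sets. By \eqref{deviation}, $E\cap f^{-n}(E)$ is covered by $N_n\leq Cd^n/n^2$ sets $U_n(p,2r)$.

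Choose $n_1$ large with $\sum_{n\geq n_1}N_nd^{-n}<1$. As $\nu$ is aperiodic, there is $E'\subset E$ of positive measure whose first return time $\tau$ is at least $n_1$. Let $\mathcal Q$ be the partition of $E'$ according to the value $n$ of $\tau$ and to the first set $U_n(p,2r)$ containing the point. Two points with the same two-sided $\mathcal Q$-itinerary stay in the same Pesin charts at all times, so they are equal by hyperbolicity. Thus $\mathcal Q$ is a generator for the first return map. Let $\bar\tau$ be the mean return time. Abramov's formula and Jensen's inequality give
$$\bar\tau\,h_\nu(f)\leq H(\mathcal Q)\leq\bar\tau\log d+\log\sum_{n\geq n_1}N_nd^{-n}<\bar\tau\log d ,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the symmetry we may assume $\kappa<0$. Proposition~\ref{measure} gives $\mu$ and (1). Corollary~\ref{stat} gives (3) and (4), and in particular ergodicity. Propositions~\ref{entropy} and \ref{exponents} give the entropy and (2). Almost every ergodic component of an adapted measure of entropy $\log d$ is adapted and has entropy $\log d$. So it equals $\mu$ by Proposition~\ref{unique}.
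\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
\emph{Step 1.} Suppose that a H\'enon map $f$ has a periodic surface. Then $Q\circ f^N=bQ$ for some nonconstant polynomial $Q$ and some $b\neq0$. Write $Q$ as a polynomial in finitely many of the functions $x_i$, $i\in\Zz$, with the least possible degree $k\geq1$. Let $Q_k$ be its homogeneous part of degree $k$.

For an itinerary $\rho=(\rho_i)_{i\in\Zz}$, let $\psi(\rho)$ be the value of $Q_k$ at the sequence given by $x_0=1$ and $x_{i+1}=\rho_ix_i$. By Step 1 of the proof of Lemma~\ref{gibbs}, there are orbits that follow any finite part of $\rho$ with $x_0\to\infty$. Along them $Q/x_0^k\to\psi(\rho)$. Hence, if $\rho'$ is the shift of $\rho$ by $Nl$ steps,
\begin{equation}\label{cocycle}
(\rho_0\cdots\rho_{Nl-1})^k\,\psi(\rho')=b\,\psi(\rho).
\end{equation}

The function $\psi$ is not identically zero. Indeed, the equations $P_i^{\rm top}(x_i,x_{i+1})=0$, $-n\leq i<n$, define a complete intersection which is a union of lines. It is reduced because the roots are simple. So if $\psi=0$, then $Q_k$ is a homogeneous combination of these polynomials, and \eqref{rec} lowers the degree $k$.

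The set $\{\psi\neq0\}$ is thus nonempty, open, closed and invariant under a full shift. So it is everything. Applying \eqref{cocycle} to the itineraries of period $l$, we find that $(\rho_0\cdots\rho_{l-1})^{Nk}=b$ for every choice of roots. Hence all ratios of two roots of the same $P_i$ are roots of unity. This proves the first assertion.

\emph{Step 2.} Consider a word with factors $F_i=L_i\circ e_i$, extended periodically. Let $\partial_x=(1,0,0)$, and let $v_i$ be its image under the linear part of $L_{i-1}$. Let $\ell_i$ be a nonzero linear form vanishing on $\partial_x$ and $v_i$. Then $\ell_{i+1}\circ F_i$ and $\ell_{i-1}\circ F_{i-1}^{-1}$ are affine, and the first is constant along $\partial_x$.

If the functions $(\ell_{i-1}\circ F_{i-1}^{-1},\,\ell_i,\,\ell_{i+1}\circ F_i)$ are coordinates for every $i$, then in these coordinates $F_i$ has the form $(y,z,\delta_ix+P_i(y,z))$. This condition and the conditions on $P_i^{\rm top}$ are Zariski open. They are satisfied by the H\'enon maps, which are such words. So a Zariski generic word is affinely conjugate to a H\'enon map, and we define its drift to be that of this map.

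The product $\prod_{i,j}\rho_{ij}^{d/d_i}$ and the ratios $\rho_{ij}/\rho_{ij'}$, $j\neq j'$, are nonconstant algebraic functions of the word. Their moduli differ from $1$ on an open dense set of full measure, where the first assertion applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BD} E. Bedford, J. Diller, Energy and invariant measures for birational surface maps, \emph{Duke Math. J.} 128 (2005).
\bibitem{BLS} E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of $\Cc^2$, IV, \emph{Invent. Math.} 112 (1993).
\bibitem{BiD} F. Bianchi, T.-C. Dinh, Every complex H\'enon map is exponentially mixing of all orders and satisfies the CLT, \emph{Forum Math. Sigma} 12 (2024).
\bibitem{BG} M. Bj\"orklund, A. Gorodnik, Central limit theorems for group actions which are exponentially mixing of all orders, \emph{J. Anal. Math.} 141 (2020).
\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.
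\bibitem{DL} J. D\'eserti, M. Leguil, Dynamics of a family of polynomial automorphisms of $\Cc^3$, a phase transition, arXiv:1606.09633.
\bibitem{DT} H. De Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes, \emph{Invent. Math.} 172 (2008).
\bibitem{DV1} H. De Th\'elin, G. Vigny, Entropy of meromorphic maps and dynamics of birational maps, \emph{M\'em. Soc. Math. Fr.} 122 (2010).
\bibitem{DV2} H. De Th\'elin, G. Vigny, Exponential mixing of all orders and CLT for generic birational maps of $\P^k$, arXiv:2402.01178.
\bibitem{Dinh} T.-C. Dinh, Decay of correlations for H\'enon maps, \emph{Acta Math.} 195 (2005).
\bibitem{DKW} T.-C. Dinh, L. Kaufmann, H. Wu, Dynamics of holomorphic correspondences on Riemann surfaces, arXiv:1808.10130.
\bibitem{DNS} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, Dynamics of horizontal-like maps in higher dimension, \emph{Adv. Math.} 219 (2008).
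\bibitem{DS1} T.-C. Dinh, N. Sibony, Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle, \emph{Ann. of Math.} 161 (2005).
\bibitem{DS2} T.-C. Dinh, N. Sibony, Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings, in \emph{Lecture Notes in Math.} 1998, Springer, 2010.
\bibitem{FW} J. E. Forn{\ae}ss, H. Wu, Classification of degree 2 polynomial automorphisms of $\Cc^3$, \emph{Publ. Mat.} 42 (1998).
\bibitem{FM} S. Friedland, J. Milnor, Dynamical properties of plane polynomial automorphisms, \emph{Ergodic Theory Dynam. Systems} 9 (1989).
\bibitem{Gromov} M. Gromov, Entropy, homology and semialgebraic geometry, \emph{Ast\'erisque} 145--146 (1987).
\bibitem{Guedj} V. Guedj, Entropie topologique des applications m\'eromorphes, \emph{Ergodic Theory Dynam. Systems} 25 (2005).
\bibitem{GS} V. Guedj, N. Sibony, Dynamics of polynomial automorphisms of $\Cc^k$, \emph{Ark. Mat.} 40 (2002).
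\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem{KS} A. Katok, J.-M. Strelcyn, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.
\bibitem{LM} H. Lomel\'{\i}, J. Meiss, Quadratic volume-preserving maps, \emph{Nonlinearity} 11 (1998).
\bibitem{LZ} M. Luo, Q. Zhou, Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds, arXiv:2610.28617.
\bibitem{Protin} F. Protin, Dynamics of non cohomologically hyperbolic automorphisms of $\Cc^3$, arXiv:1911.11231.
\bibitem{Sib} N. Sibony, Dynamique des applications rationnelles de $\P^k$, \emph{Panor. Synth\`eses} 8 (1999).
\bibitem{Vigny} G. Vigny, Exponential decay of correlations for generic birational maps of $\P^k$, arXiv:1304.6955.
\end{thebibliography}

\end{document}
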